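\documentclass{elsart}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{frontmatter}

\title{Lindel\"of function spaces and their squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Continuum Hypothesis, we construct a compact space $K$
such that $C(K)$ is hereditarily Lindel\"of in the weak topology,
while $C_p(K)\times C_p(K)$ contains an uncountable closed discrete
set. On the other hand, Martin's axiom for $\aleph_1$ dense sets
implies that countable products of Lindel\"of spaces $C_p(K)$, with
$K$ compact, are Lindel\"of, and the Proper Forcing Axiom implies the
same for Banach spaces with their weak topologies. Thus
Arhangel'skii's problem on the square of a Lindel\"of space $C_p(X)$
is undecidable in ZFC for compact $X$. So is Corson's problem on the
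square of a weakly Lindel\"of Banach space, provided that the Proper
Forcing Axiom is consistent.
\end{abstract}

\begin{keyword}
Lindel\"of space, pointwise convergence, weak topology, dependence on
coordinates, Continuum Hypothesis, Martin's axiom

AMS Subject Classification: Primary 54C35, 46B26, 54D20, 54A35.
\end{keyword}
\end{frontmatter}

\section{Introduction}

The systematic study of covering properties of the weak topology goes
back to H.~H.~Corson \cite{C}. A Banach space is called {\it weakly
Lindel\"of} if it is a Lindel\"of space in its weak topology.
M.~Talagrand showed that weakly compactly generated spaces have this
property (see \cite{Ta}). The following question is known as {\it
Corson's problem}: is $E\times E$ weakly Lindel\"of whenever the
Banach space $E$ is?

All topological spaces below are Tychonoff. We write $C_p(X)$ for the
space of continuous real functions on $X$ with the topology of
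pointwise convergence. For compact $K$ the space $C(K)$ carries the
supremum norm. The counterpart of Corson's problem for the pointwise
topology is {\it Arhangel'skii's problem} (see \cite{A1,A2}): is
$C_p(X)\times C_p(X)$ Lindel\"of whenever $C_p(X)$ is, at least for
compact $X$? The same question for the hereditary Lindel\"of property
is {\it Velichko's problem} (see \cite{V,A3}).

The next theorem collects some known positive answers.

\begin{theorem} {\it If $C_p(X)$ is Lindel\"of, then so is its square
in each of the following cases:

$(i)$ $X$ is a Corson compact space ({\bf K.~Alster and R.~Pol}
\cite{AP}, {\bf S.~P.~Gul'ko});

$(ii)$ $X$ is compact and zero-dimensional ({\bf R.~Pol}, see
\cite[Chapter IV]{A2});

$(iii)$ $X$ is strongly zero-dimensional ({\bf O.~Okunev} \cite{O}).}
\end{theorem}

For two different factors, O.~Okunev and K.~Tamano \cite{OT} found
$\sigma$-compact spaces $X$ and $Y$ such that $C_p(X)$ and $C_p(Y)$
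are Lindel\"of and their product is not.

Additional axioms are known to matter in this area. We use the
abbreviations CH for the Continuum Hypothesis, ${\rm MA}_{\aleph_1}$
for Martin's axiom for $\aleph_1$ dense sets, and PFA for the Proper
Forcing Axiom. Recall that PFA implies ${\rm MA}+\neg{\rm CH}$, which
implies ${\rm MA}_{\aleph_1}$. K.~Kunen constructed under CH a
nonmetrizable compact space $K$ for which all finite powers of $C(K)$
are hereditarily Lindel\"of in the weak topology (see \cite{N}), and
S.~Todor\v{c}evi\'c \cite{T2} obtained such a space from
$\mathfrak b=\aleph_1$. In contrast, O.~Okunev and E.~Reznichenko
\cite{OR} proved under ${\rm MA}_{\aleph_1}$ that a separable compact
space $K$ with Lindel\"of $C_p(K)$ is metrizable. A.~V.~Arhangel'skii
\cite{A3} showed that a positive answer to Velichko's problem is
consistent.

Section 2 uses dependence on coordinates, a notion by which
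V.~V.~Mykhaylyuk \cite{M}
studied Namioka spaces. There a compact space is placed in
${\mathbb R}^T$, and the dependence of a function on a set of
coordinates is tested on pairs of points which agree on this set. Up
to $\varepsilon$, each function needs only finitely many coordinates.
Their number is bounded for a large family of functions, and this
family is then tested on pairs taken from successive layers of an
increasing chain of countable sets of coordinates
\cite[Proposition 2.2 and Theorem 3.1]{M}.

Here we consider similar pairs for chains of length $\omega_1$. In Section 3
we give positive answers to Arhangel'skii's problem for compact
spaces under ${\rm MA}_{\aleph_1}$ and to Corson's problem under PFA.
In Section 4 we construct under CH one compact space which answers all
three problems in the negative. We know of no earlier counterexample
to any of them, under any axiom. The resulting independence statements
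form Theorem 5.2. We do not decide whether Arhangel'skii's problem has
a noncompact counterexample in ZFC.

\section{Dependence on coordinates and pairs of points}

In this section $K$ is a nonempty compact subset of
${\mathbb R}^{\omega_1}$. For $\delta<\omega_1$ put
$$
R_\delta=\{(s,t)\in K^2: s|_\delta=t|_\delta\}.
$$
We say that $f\in C(K)$ {\it splits} a pair $(s,t)$ if $f(s)\ne f(t)$.
Let $C_\delta$ be the set of all $f\in C(K)$ which split no pair from
$R_\delta$, that is, which {\it depend on the coordinates below
$\delta$}.

\begin{proposition} {\it Each $C_\delta$ is norm separable, and
$C(K)=\bigcup_{\delta<\omega_1}C_\delta$. If $\delta$ is a limit
ordinal, then $\bigcup_{\gamma<\delta}C_\gamma$ is norm dense in
$C_\delta$.}
\end{proposition}

{\bf Proof.} The members of $C_\delta$ correspond to the continuous
functions on the projection of $K$ to ${\mathbb R}^\delta$. By the
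Stone--Weierstrass theorem, $C_\delta$ is the closure of the set of
polynomials in the coordinates below $\delta$, and $C(K)$ is the
closure of the set of polynomials in all coordinates. The three
assertions follow.\hfill$\diamondsuit$

We now show that countably many pairs from each layer suffice to test
dependence. If $\Gamma\subseteq\omega_1$ is closed and unbounded and
$\delta\in\Gamma$, then $\delta^+$ denotes the next element of
$\Gamma$.

\begin{proposition} {\it There are a closed unbounded set
$\Gamma\subseteq\omega_1$ containing $0$ and countable sets
$P_\delta\subseteq R_\delta$, $\delta\in\Gamma$, with the following
property. If $\gamma\in\Gamma$ and $f\in C(K)\setminus C_\gamma$, then
$f$ splits a pair from $P_\delta$ for some $\delta\in\Gamma$ with
$\delta\geq\gamma$.}
\end{proposition}

{\bf Proof.} Each $R_\gamma$ has weight at most $\aleph_1$, so it has
a dense subset $\{w_{\gamma,\xi}:\xi<\omega_1\}$. Call a subset of
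$K^2$ {\it basic} if it is given by finitely many conditions
$s(\alpha)\in J$ or $t(\alpha)\in J$, where the sets $J$ are open
intervals with rational ends. Let $\Gamma$ consist of all $\delta$
such that, for every $\gamma<\delta$, each basic set which involves
only coordinates below $\delta$ and meets $R_\gamma$ contains some
$w_{\gamma,\xi}$ with $\xi<\delta$. This set is closed and contains
$0$. It is unbounded by the usual closing-off argument, since each
$\delta$ gives only countably many requirements.

Let $\gamma<\delta\in\Gamma$, and let $N_{\gamma,\delta}$ be the
closure of $\{w_{\gamma,\xi}:\xi<\delta\}$. The projection of
$N_{\gamma,\delta}$ to the coordinates below $\delta$ is compact and
dense in the projection of $R_\gamma$. Hence the two projections
coincide.

For $\delta\in\Gamma$ we put into $P_\delta$ all pairs
$w_{\delta,\xi}$ with $\xi<\delta^+$. In addition, for each pair
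$(s,t)=w_{\gamma,\xi}$ with $\gamma<\delta$ and $\xi<\delta^+$ we
choose $(s',t')\in N_{\gamma,\delta}$ with $s'|_\delta=s|_\delta$ and
$t'|_\delta=t|_\delta$, and put $(s,s')$ and $(t,t')$ into $P_\delta$.

Let $\gamma\in\Gamma$ and $f\notin C_\gamma$. Take the least $\xi$
such that $f$ splits $(s,t)=w_{\gamma,\xi}$. If $\xi<\gamma^+$, this
pair belongs to $P_\gamma$. Otherwise $\delta\leq\xi<\delta^+$ for
some $\delta\in\Gamma$ with $\delta>\gamma$. By the minimality of
$\xi$ and by continuity, $f$ splits no pair from $N_{\gamma,\delta}$.
So $f(s')=f(t')$ for the pair chosen above, and $f$ splits $(s,s')$ or
$(t,t')$.\hfill$\diamondsuit$

\begin{corollary} {\it For every $\varepsilon>0$ there is a family
$(\delta_\lambda,z_\lambda,U_\lambda)_{\lambda\in\Lambda}$, where
$\delta_\lambda<\omega_1$, $z_\lambda\in C(K)$ and $U_\lambda$ is open
in $C_p(K)$, such that:

$a)$ for each $\delta<\omega_1$ only countably many $\lambda$ have
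$\delta_\lambda=\delta$;

$b)$ if $\delta_\lambda>0$, then
$U_\lambda=\{f:|f(s_\lambda)-f(t_\lambda)|>1/k_\lambda\}$ for some
$(s_\lambda,t_\lambda)\in R_{\delta_\lambda}$ and
$k_\lambda\in\mathbb N$;

$c)$ for each $f\in C(K)$ there is $\lambda$ with $f\in U_\lambda$ and
$\|f-z_\lambda\|<\varepsilon$.}
\end{corollary}

{\bf Proof.} Take $\Gamma$ and $P_\delta$ from Proposition 2.2, and
countable dense sets $Q_\delta\subseteq C_{\delta^+}$. Our family
consists of the triples $(0,z,C(K))$ with $z\in Q_0$ and the triples
$(\delta,z,\{f:|f(s)-f(t)|>1/k\})$ with $0<\delta\in\Gamma$,
$z\in Q_\delta$, $(s,t)\in P_\delta$ and $k\in\mathbb N$. Conditions
$a)$ and $b)$ are clear.

Given $f$, take the least $\gamma\in\Gamma$ with
${\rm dist}(f,C_{\gamma^+})<\varepsilon$. If $\gamma=0$, a triple of
the first kind satisfies $c)$. Let $\gamma>0$. The union of the sets
$C_{\beta^+}$, $\beta\in\Gamma\cap\gamma$, is dense in $C_\gamma$, so
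$f\notin C_\gamma$. Thus $f$ splits a pair from some $P_\delta$ with
$\delta\geq\gamma$. Since ${\rm dist}(f,Q_\delta)<\varepsilon$, a
triple of the second kind satisfies $c)$.\hfill$\diamondsuit$

\section{Martin's axiom and Lindel\"of products}

In this section we obtain the positive answers.

A space has {\it countable tightness} if every point in the closure of
a set lies in the closure of a countable subset of that set. Among
compact spaces this property is preserved by continuous images and by
finite products (see \cite[3.12.8]{E}). A point is called {\it a
condensation point} of a family $(x_\alpha)_{\alpha\in A}$ if each of
its neighborhoods contains $x_\alpha$ for uncountably many
$\alpha\in A$. In a Lindel\"of space every family with an uncountable
index set has a condensation point.

\begin{theorem} {\it Assume ${\rm MA}_{\aleph_1}$. Let $K$ be a
compact space of countable tightness, let
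$(x_\alpha)_{\alpha<\omega_1}$ be a family in $C(K)$ and let
$\varepsilon>0$. Then there is an uncountable set $A\subseteq\omega_1$
for which one of the following holds:

$(i)$ there is $z\in C(K)$ such that the set
$\{\alpha\in A:|x_\alpha(t)-z(t)|>\varepsilon\}$ is countable for
every $t\in K$;

$(ii)$ the family $(x_\alpha)_{\alpha\in A}$ has no condensation point
in $C_p(K)$.}
\end{theorem}

{\bf Proof.} Let $q:K\to{\mathbb R}^{\omega_1}$ be given by
$q(t)=(x_\alpha(t))_{\alpha<\omega_1}$. The space $q(K)$ has countable
tightness, and $f\mapsto f\circ q$ identifies $C_p(q(K))$ with a
closed subspace of $C_p(K)$ containing all $x_\alpha$. So we may
assume that $K\subseteq{\mathbb R}^{\omega_1}$ and
$x_\alpha(t)=t(\alpha)$.

Choose a dense set $\{d_\xi:\xi<\omega_1\}$ in $K$ and put
$D_\delta=\{d_\xi:\xi<\delta\}$. Countable tightness gives
$K=\bigcup_{\delta<\omega_1}\overline{D_\delta}$. Suppose that there
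is $z\in C(K)$ such that, for every $\delta$, uncountably many
$\alpha$ satisfy $|x_\alpha-z|\leq\varepsilon$ on $D_\delta$. Choose
such indices $\alpha_\delta$ strictly increasing with $\delta$. If
$t\in\overline{D_\gamma}$, then
$|x_{\alpha_\delta}(t)-z(t)|\leq\varepsilon$ for all
$\delta\geq\gamma$. Hence $(i)$ holds for
$A=\{\alpha_\delta:\delta<\omega_1\}$.

In the remaining case, for each $z\in C(K)$ there are countable sets
$D(z)\subseteq K$ and $S(z)\subseteq\omega_1$ such that
\begin{equation}\label{far}
\mbox{for every }\alpha\notin S(z)\mbox{ there is }t\in D(z)
\mbox{ with }|x_\alpha(t)-z(t)|>\varepsilon .
\end{equation}
We shall obtain $(ii)$. Take the family from Corollary 2.3 and note
that $|\Lambda|\leq\aleph_1$. For $\lambda\in\Lambda$ and a finite set
$T\subseteq K$ consider the open set
$$
V(\lambda,T)=\{f\in U_\lambda:|f(t)-z_\lambda(t)|<\varepsilon
\mbox{ for all }t\in T\}.
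$$
Let $\mathbb P$ be the set of all pairs $(a,F)$ such that
$a\subseteq\omega_1$ is finite, $F$ is a function on a finite subset
of $\Lambda$, each $F(\lambda)$ is a finite subset of $D(z_\lambda)$,
and
\begin{equation}\label{cond}
x_\alpha\notin V(\lambda,F(\lambda))\quad\mbox{for all }
\lambda\in{\rm dom}\,F\mbox{ and }\alpha\in a\setminus S(z_\lambda).
\end{equation}
A pair $(a',F')$ extends $(a,F)$ if $a\subseteq a'$ and the function
$F'$ extends $F$. By (\ref{far}), any $\lambda$ can be added to the
domain of $F$: take one point of $D(z_\lambda)$ for each
$\alpha\in a\setminus S(z_\lambda)$. So the sets
$\{(a,F):\lambda\in{\rm dom}\,F\}$ are dense in $\mathbb P$.

We claim that $\mathbb P$ satisfies the countable chain condition. Let
$(a_\xi,F_\xi)\in\mathbb P$ for $\xi<\omega_1$. Passing to an
uncountable subfamily, we may assume that the domains of the $F_\xi$
form a $\Delta$-system with root $\Lambda_*$. Since the sets $D(z)$
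are countable, we may also assume that all $F_\xi$ agree on
$\Lambda_*$. Put $\Lambda_\xi={\rm dom}\,F_\xi\setminus\Lambda_*$.
These sets are pairwise disjoint. By Corollary 2.3, for each
$\beta<\omega_1$ only countably many of them contain a $\lambda$ with
$\delta_\lambda\leq\beta$. After a further thinning there are
therefore integers $n\geq0$ and $k\geq1$ such that $|\Lambda_\xi|=n$,
all $\lambda\in\Lambda_\xi$ have $\delta_\lambda>0$ and
$k_\lambda\leq k$, and $a_\eta\subseteq\delta_\lambda$ whenever
$\eta<\xi$ and $\lambda\in\Lambda_\xi$. If $n=0$, any two of our
conditions are compatible. Let $n\geq1$.

Let $w_\xi\in(K^2)^n$ list the pairs $(s_\lambda,t_\lambda)$,
$\lambda\in\Lambda_\xi$. Define continuous functions on $(K^2)^n$ by
$$
g_\eta\bigl((s_1,t_1),\dots,(s_n,t_n)\bigr)=
\sum_{j=1}^n\sum_{\alpha\in a_\eta}|s_j(\alpha)-t_j(\alpha)|.
$$
Then $g_\eta(w_\xi)=0$ for $\eta<\xi$. Let $w$ be a condensation point
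of $(w_\xi)_{\xi<\omega_1}$. It satisfies $g_\eta(w)=0$ for all
$\eta$. Since $(K^2)^n$ has countable tightness,
$w\in\overline{\{w_\xi:\xi<\eta\}}$ for some $\eta$. Thus there is
$\xi<\eta$ with $g_\eta(w_\xi)<1/k$, and we also have
$g_\xi(w_\eta)=0$. It follows that $x_\alpha\notin U_\lambda$ both for
$\alpha\in a_\eta$, $\lambda\in\Lambda_\xi$ and for $\alpha\in a_\xi$,
$\lambda\in\Lambda_\eta$. Hence $(a_\xi\cup a_\eta,F_\xi\cup F_\eta)$
satisfies (\ref{cond}), and the claim is proved.

Call a condition {\it bounded} if there is $\beta<\omega_1$ such that
$a\subseteq\beta$ for all its extensions $(a,F)$. The bounded
conditions are not dense. Indeed, otherwise some maximal antichain
would consist of bounded conditions. It would be countable, so one
$\beta$ would serve for all its members, and the condition
$(\{\beta\},\emptyset)$ would be compatible with none of them. So
there is $p\in\mathbb P$ without bounded extensions. Each set
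$\{(a,F):a\not\subseteq\beta\}$, $\beta<\omega_1$, is dense among the
extensions of $p$.

By ${\rm MA}_{\aleph_1}$ there is a filter which meets all these sets
and all the sets $\{(a,F):\lambda\in{\rm dom}\,F\}$. Taking unions
over the filter, we get an uncountable set $A\subseteq\omega_1$ and a
function $F$ on the whole of $\Lambda$ such that
$x_\alpha\notin V(\lambda,F(\lambda))$ for
$\alpha\in A\setminus S(z_\lambda)$. By Condition $c)$ of Corollary
2.3, the open sets $V(\lambda,F(\lambda))$ cover $C_p(K)$. This gives
$(ii)$.\hfill$\diamondsuit$

We shall use the following case of Baturov's theorem
\cite[Theorem III.6.1]{A2}: if $X$ is $\sigma$-compact, then a
subspace of $C_p(X)$ without uncountable closed discrete subsets is
Lindel\"of.

\begin{theorem} {\it Assume ${\rm MA}_{\aleph_1}$. For $n\in\mathbb N$
let $K_n$ be a compact space of countable tightness and let $Y_n$ be a
Lindel\"of subspace of $C_p(K_n)$ which is norm closed. Then
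$\prod_{n=1}^\infty Y_n$ is Lindel\"of.}
\end{theorem}

{\bf Proof.} The product is a subspace of $C_p(\bigoplus_nK_n)$. By
Baturov's theorem, it suffices to find in it a condensation point of
any given family of its points $x_\alpha=(x_\alpha^n)_{n=1}^\infty$,
$\alpha<\omega_1$.

Enumerate the pairs $(n,k)\in{\mathbb N}^2$ and put $A_0=\omega_1$. If
$(n,k)$ is the $m$-th pair, apply Theorem 3.1 to
$(x_\alpha^n)_{\alpha\in A_{m-1}}$ with $\varepsilon=1/k$. Case $(ii)$
is impossible because $Y_n$ is Lindel\"of. We obtain an uncountable
set $A_m\subseteq A_{m-1}$ and $z_{n,k}\in C(K_n)$ such that, for each
$t\in K_n$,
$$
|x_\alpha^n(t)-z_{n,k}(t)|\leq 1/k
\quad\mbox{for all but countably many }\alpha\in A_m .
$$
The family $(x_\alpha^n)_{\alpha\in A_m}$ has a condensation point
$y\in Y_n$, and $\|y-z_{n,k}\|\leq1/k$. Moreover,
$\|z_{n,k}-z_{n,l}\|\leq1/k+1/l$, since the sets $A_m$ decrease. So
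$(z_{n,k})_{k=1}^\infty$ converges in norm to some $z_n\in Y_n$, and
$\|z_n-z_{n,k}\|\leq1/k$.

A basic neighborhood of $z=(z_n)_{n=1}^\infty$ involves finitely many
$n$ and finitely many points of each $K_n$. For large $m$ it therefore
contains $x_\alpha$ for all but countably many $\alpha\in A_m$. Thus
$z$ is a condensation point.\hfill$\diamondsuit$

To apply this theorem we need three known results on tightness.

$(t_1)$ If $C_p(K)$ is Lindel\"of, then $K$ has countable tightness
(M.~O.~Asanov, see \cite[Theorem I.4.1]{A2}).

$(t_2)$ Under ${\rm MA}+\neg{\rm CH}$, if $K$ is compact and $C(K)$ is
weakly Lindel\"of, then the space $P(K)$ of Radon probability measures
on $K$ has countable tightness in the weak$^*$ topology
(R.~Frankiewicz, G.~Plebanek and C.~Ryll-Nardzewski \cite{FPR}).

$(t_3)$ Under PFA, the dual unit ball of a weakly Lindel\"of Banach
space has countable tightness in the weak$^*$ topology
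(A.~V.~Arhangel'skii, see \cite[Chapter IV]{A2}; see also \cite{MP}).

The results of \cite{FPR} and \cite{MP} are stated for Corson's
property (C), which every weakly Lindel\"of Banach space has.

\begin{corollary} {\it The product of countably many Lindel\"of spaces
$Y_n$ is Lindel\"of in each of the following cases:

$(i)$ ${\rm MA}_{\aleph_1}$ holds and $Y_n=C_p(K_n)$ with $K_n$
compact;

$(ii)$ ${\rm MA}+\neg{\rm CH}$ holds and $Y_n$ is $C(K_n)$ with the
weak topology, where $K_n$ is compact;

$(iii)$ PFA holds and each $Y_n$ is a Banach space with the weak
topology.}
\end{corollary}

{\bf Proof.} Case $(i)$ follows from $(t_1)$ and Theorem 3.2. In case
$(ii)$ let $L_n=P(K_n)$, and in case $(iii)$ let $L_n$ be the dual
unit ball of $Y_n$. The natural embedding of $Y_n$ into $C(L_n)$ is an
isometry, and it carries the weak topology to the pointwise one. It
remains to use $(t_2)$ or $(t_3)$ and Theorem
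3.2.\hfill$\diamondsuit$

\section{The Continuum Hypothesis and a non-Lindel\"of square}

In this section we construct the counterexample. We replace $\aleph_1$
points of a metrizable compact space by circles, using resolutions in
the sense of V.~V.~Fedorchuk \cite{F}. As in the split Cantor sets of
\cite{BK}, each new coordinate is built from older ones. The reason
for using circles is the following. A real function on a circle takes
all its values on an arc which misses one of three fixed open sets,
whereas the identity map of the circle, a pair of real functions, does
not.

Let ${\mathbb T}\subseteq{\mathbb R}^2$ be the unit circle. Fix
pairwise disjoint open arcs $O_1,O_2,O_3$ and points $u_i\in O_i$.
Each $I_i={\mathbb T}\setminus O_i$ is a closed arc. Choose countable
uniformly dense sets ${\mathcal H}_i\subseteq C({\mathbb T},I_i)$ and
$\Phi\subseteq C({\mathbb T})$, and put
${\mathcal H}={\mathcal H}_1\cup{\mathcal H}_2\cup{\mathcal H}_3$.

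\begin{proposition} {\it Let $\varphi\in C({\mathbb T})$, let $\mu$ be
a finite positive Borel measure on $\mathbb T$ and let
$\varepsilon>0$. Then $\int|\varphi\circ h-\varphi|\,d\mu<\varepsilon$
for some $h\in\mathcal H$.}
\end{proposition}

{\bf Proof.} Fix a point of maximum and a point of minimum of
$\varphi$. Some $O_i$ contains neither of them. Since $I_i$ is
connected, $\varphi(I_i)=\varphi({\mathbb T})$.

Let $\theta>0$. Cutting $\mathbb T$ at points which are not atoms of
$\mu$, we find pairwise disjoint closed arcs $J_1,\dots,J_m$ such that
$\varphi$ has oscillation less than $\theta$ on each of them and
$\mu({\mathbb T}\setminus\bigcup_lJ_l)<\theta$. Choose $v_l\in I_i$
with $\varphi(v_l)\in\varphi(J_l)$. By the Tietze theorem there is a
continuous $h_0:{\mathbb T}\to I_i$ equal to $v_l$ on $J_l$ for every
$l$. Then
$$
\int|\varphi\circ h_0-\varphi|\,d\mu\leq
\theta\mu({\mathbb T})+2\theta\|\varphi\|.
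$$
Take $\theta$ small and $h\in{\mathcal H}_i$ close to
$h_0$.\hfill$\diamondsuit$

Fix distinct points $p_\alpha\in2^\omega$, $\alpha<\omega_1$. For an
$n$-tuple $a$ of countable ordinals put
$p_a=(p_{a(1)},\dots,p_{a(n)})$. The next proposition is the only
place where CH is used. It is a colored form of the combinatorial
property behind the spaces of Kunen and Todor\v{c}evi\'c \cite{N,T2}.

\begin{proposition} {\it Assume CH. There are sets
$H_\alpha\subseteq\alpha$ and maps $c_\alpha:H_\alpha\to\mathcal H$,
$\alpha<\omega_1$, such that:

$(i)$ every neighborhood of $p_\alpha$ contains $p_\beta$ for all but
finitely many $\beta\in H_\alpha$;

$(ii)$ if $h_1,\dots,h_n\in\mathcal H$ and $a_\xi$, $\xi<\omega_1$,
are strictly increasing $n$-tuples of countable ordinals with pairwise
disjoint ranges, then there are $\xi<\eta$ such that
$a_\xi(j)\in H_{a_\eta(j)}$ and $c_{a_\eta(j)}(a_\xi(j))=h_j$ for all
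$j\leq n$.}
\end{proposition}

{\bf Proof.} In this proof $\alpha^n$ denotes the set of $n$-tuples of
ordinals below $\alpha$. Using CH, list as
$(G_\gamma)_{\gamma<\omega_1}$ all countable subsets of the sets
$\omega_1^n$, $n\in\mathbb N$. Once $H_\beta$ and $c_\beta$ are
defined, for $G\subseteq\omega_1^n$, $j\leq n$ and $h\in\mathcal H$ we
put
$$
G[\beta,j,h]=\{a\in G:a(j)\in H_\beta\mbox{ and }c_\beta(a(j))=h\}.
$$

At stage $\alpha$ let ${\mathcal G}_\alpha$ be the smallest family
which contains every $G_\gamma$ with $\gamma<\alpha$ all of whose
entries are below $\alpha$, and which is closed under the operations
$G\mapsto G[\beta,j,h]$ with $\beta<\alpha$. This family is countable.
{\it A task} is a quadruple $(G,j,h,V)$, where
$G\in{\mathcal G}_\alpha$, $G\subseteq\alpha^n$, $j\leq n$,
$h\in\mathcal H$, $V$ is clopen in $(2^\omega)^n$ and
$$
p_\alpha\in\overline{\{p_{a(j)}:a\in G,\ p_a\in V\}}.
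$$
The set under the closure does not contain $p_\alpha$, so it has
infinitely many points in each neighborhood of $p_\alpha$. List the
tasks in a finite or infinite sequence $(G^m,j_m,h^m,V_m)$. Choose
successively tuples $a^m\in G^m$ with $p_{a^m}\in V_m$ so that the
ordinals $\beta_m=a^m(j_m)$ are distinct and
$p_{\beta_m}|_m=p_\alpha|_m$. Let $H_\alpha$ be the set of all
$\beta_m$, and let $c_\alpha(\beta_m)=h^m$. Then $(i)$ holds.

Let $G\in{\mathcal G}_\alpha$, $G\subseteq\alpha^n$ and
$h\in\mathcal H$, and let $b\in\omega_1^n$ satisfy $b(j)=\alpha$. Then
\begin{equation}\label{keep}
p_b\in\overline{\{p_a:a\in G\}}\quad\mbox{implies}\quad
p_b\in\overline{\{p_a:a\in G[\alpha,j,h]\}},
\end{equation}
because in this case $(G,j,h,V)$ is a task for every clopen
neighborhood $V$ of $p_b$.

To prove $(ii)$, choose $\xi_0<\omega_1$ such that
$\{p_{a_\xi}:\xi<\xi_0\}$ is dense in $\{p_{a_\xi}:\xi<\omega_1\}$,
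and put $L_0=\{a_\xi:\xi<\xi_0\}$. There is $\delta<\omega_1$ such
that $L_0\in{\mathcal G}_\alpha$ for all $\alpha\geq\delta$. Since the
ranges of the tuples are disjoint, $a_\eta(1)\geq\delta$ for some
$\eta\geq\xi_0$. Put $L_j=L_{j-1}[a_\eta(j),j,h_j]$ for $j=1,\dots,n$.
As $a_\eta$ is increasing, $L_{j-1}\in{\mathcal G}_{a_\eta(j)}$.
Applying (\ref{keep}) $n$ times, we get
$p_{a_\eta}\in\overline{\{p_a:a\in L_n\}}$. So $L_n$ contains some
$a_\xi$, and the pair $\xi<\eta$ is as required.\hfill$\diamondsuit$

Put $B=2^\omega\cup(2^{<\omega}\times\{1,2,3\})$. For
$\sigma\in2^{<\omega}$ let
$$
B_\sigma=\{p\in2^\omega:\sigma\subseteq p\}\cup
\{(\tau,i):\sigma\subseteq\tau,\ i=1,2,3\}.
$$
We declare the points $(\tau,i)$ isolated and take the sets $B_{p|_m}$
as basic neighborhoods of $p\in2^\omega$. Then $B$ is a
zero-dimensional metrizable compact space, and the sets $B_\sigma$ are
clopen. The projections of $B\times{\mathbb T}^{\alpha}$ onto $B$ and
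onto the $\beta$-th circle, as well as their restrictions to
subspaces, are denoted by $\pi$ and $x_\beta$.

\begin{proposition} {\it Let $H_\alpha$ and $c_\alpha$ be as in
Proposition 4.2. There is a compact set
$K\subseteq B\times{\mathbb T}^{\omega_1}$ with the following
properties, where $Z_\alpha=K\cap\pi^{-1}(p_\alpha)$:

$a)$ $x_\alpha$ maps $Z_\alpha$ homeomorphically onto $\mathbb T$, and
over each $b\in B\setminus\{p_\alpha:\alpha<\omega_1\}$ there is
exactly one point of $K$, which we identify with $b$;

$b)$ $x_\alpha(p_\alpha|_m,i)=u_i$ for all $m$ and $i$;

$c)$ if $\beta\in H_\alpha$, then
$x_\alpha=c_\alpha(\beta)\circ x_\beta$ on $Z_\beta$;

$d)$ if $\beta\ne\alpha$, then $x_\alpha(Z_\beta)\subseteq I_i$ for
some $i$.}
\end{proposition}

{\bf Proof.} We define compact sets
$K_\alpha\subseteq B\times{\mathbb T}^\alpha$, $\alpha\leq\omega_1$,
each of which projects onto the previous ones. The fiber of $K_\alpha$
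over $p_\beta$, $\beta<\alpha$, will be mapped by $x_\beta$
homeomorphically onto $\mathbb T$, and all other fibers will be
singletons. Put $K_0=B$. At limit stages take the inverse limit, which
preserves these properties.

Suppose that $K_\alpha$ is defined. By Proposition 4.2$(i)$, for each
$\beta\in H_\alpha$ there is a finite initial segment $\sigma_\beta$
of $p_\beta$ which is an initial segment neither of $p_\alpha$ nor of
any $p_\gamma$ with $\gamma\in H_\alpha\setminus\{\beta\}$. The sets
$B_{\sigma_\beta}$, $\beta\in H_\alpha$, and the singletons
$\{(p_\alpha|_m,i)\}$ are pairwise disjoint clopen subsets of
$B\setminus\{p_\alpha\}$. Each neighborhood of $p_\alpha$ contains all
but finitely many of them, so they form a locally finite family in
$B\setminus\{p_\alpha\}$. Therefore the formula
$$
g_\alpha(t)=\begin{cases}
c_\alpha(\beta)(x_\beta(t)),&\mbox{if }\pi(t)\in B_{\sigma_\beta},\
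\beta\in H_\alpha,\\
u_i,&\mbox{if }\pi(t)=(p_\alpha|_m,i)\mbox{ for some }m,\\
u_1,&\mbox{otherwise,}
\end{cases}
$$
defines a continuous map of $K_\alpha\setminus\{t_\alpha\}$ into
$\mathbb T$, where $t_\alpha$ is the only point of $K_\alpha$ over
$p_\alpha$. Let $K_{\alpha+1}$ be the union of the graph of $g_\alpha$
and the set $\{t_\alpha\}\times\mathbb T$. It is closed in
$K_\alpha\times\mathbb T$ and has the required fibers.

The space $K=K_{\omega_1}$ satisfies $a)$, $b)$ and $c)$ by
construction. If $\beta\ne\alpha$, then $x_\alpha(Z_\beta)$ lies in
the range of a member of $\mathcal H$ or equals
$\{u_1\}\subseteq I_2$. This gives $d)$.\hfill$\diamondsuit$

In the rest of this section $K$ is this space, and preimages under
$\pi$ are taken in $K$. Each point of $K$ is determined by the values
of $\pi$ and of at most one $x_\alpha$. So it is a $G_\delta$-point,
and $K$ is first countable.

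\begin{proposition} {\it The maps $x_\alpha$, $\alpha<\omega_1$, form
an uncountable closed discrete subset of
$C_p(K,{\mathbb R}^2)=C_p(K)\times C_p(K)$.}
\end{proposition}

{\bf Proof.} Let $y$ belong to the closure of
$\{x_\alpha:\alpha<\omega_1\}$. It suffices to find a neighborhood of
$y$ which contains $x_\alpha$ for at most one $\alpha$.

For $\sigma\in2^m$ let $M_\sigma$ be the closed set of all
$f\in C_p(K,{\mathbb R}^2)$ such that $f(\sigma|_l,i)=u_i$ for all
$l\leq m$ and all $i$. By Condition $b)$, the finite union
$\bigcup_{\sigma\in2^m}M_\sigma$ contains every $x_\alpha$, and hence
contains $y$. K\"onig's lemma gives $p\in2^\omega$ with
$y(p|_m,i)=u_i$ for all $m$ and $i$. Let $s_i$ be a cluster point in
$K$ of the sequence $((p|_m,i))_{m=1}^\infty$. Then $\pi(s_i)=p$ and
$y(s_i)=u_i$. So the fiber over $p$ is not a singleton. Hence
$p=p_\beta$ for some $\beta$, and $s_1,s_2,s_3\in Z_\beta$. The set
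$$
\{f\in C_p(K,{\mathbb R}^2):f(s_i)\notin I_i\mbox{ for }i=1,2,3\}
$$
is a neighborhood of $y$. By Condition $d)$ it contains no $x_\alpha$
with $\alpha\ne\beta$.\hfill$\diamondsuit$

Next we show that, up to $\varepsilon$, a real function on $K$ locally
depends on at most one of the coordinates $x_\alpha$.

\begin{proposition} {\it Let $f\in C(K)$, let $\nu$ be a Radon
probability measure on $K$ and let $\varepsilon>0$. Then there are
$n\geq0$, a partition of $B$ into clopen sets $W_0,W_1,\dots,W_n$, a
locally constant function $\psi:W_0\to\mathbb Q$, ordinals
$\alpha_1<\dots<\alpha_n$ with $p_{\alpha_j}\in W_j$, functions
$\varphi_1,\dots,\varphi_n\in\Phi$ and maps
$h_1,\dots,h_n\in\mathcal H$ such that:

$(i)$ $|f-\psi\circ\pi|<\varepsilon$ on $\pi^{-1}(W_0)$, and
$|f-\varphi_j\circ x_{\alpha_j}|<\varepsilon$ on $\pi^{-1}(W_j)$ for
$1\leq j\leq n$;

$(ii)$ $\sum_{j=1}^n\nu(\pi^{-1}(W_j)\setminus Z_{\alpha_j})
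<\varepsilon$;

$(iii)$ $\sum_{j=1}^n\int_{Z_{\alpha_j}}
|\varphi_j\circ h_j\circ x_{\alpha_j}-\varphi_j\circ x_{\alpha_j}|
\,d\nu<\varepsilon$.}
\end{proposition}

{\bf Proof.} As in Proposition 2.1, $f$ depends on countably many
coordinates, so it factors through some $K_\delta$ with
$\delta<\omega_1$. Hence $f$ is constant on the fiber over each point
outside $N=\{p_\beta:\beta<\delta\}$. Choose positive numbers
$\varepsilon_\beta$, $\beta<\delta$, with sum less than $\varepsilon$.

Since $\pi$ is a closed map, each open set containing $\pi^{-1}(b)$
contains $\pi^{-1}(W)$ for some clopen neighborhood $W$ of $b$. Thus
every $b\notin N$ has a clopen neighborhood $W(b)$ such that on
$\pi^{-1}(W(b))$ the function $f$ differs from a rational constant by
less than $\varepsilon$. For $b=p_\beta\in N$, Condition $a)$ gives
$\varphi\in\Phi$ with $|f-\varphi\circ x_\beta|<\varepsilon$ on
$Z_\beta$. In this case choose a clopen neighborhood $W(b)$ so small
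that this inequality holds on $\pi^{-1}(W(b))$ and
$\nu(\pi^{-1}(W(b))\setminus Z_\beta)<\varepsilon_\beta$.

Take distinct points $b_1,\dots,b_m$ such that the sets $W(b_l)$ cover
$B$. Choose disjoint clopen neighborhoods $V_l\subseteq W(b_l)$ of
these points. Add each remaining point of $B$ to $V_l$, where $l$ is
the least index such that $W(b_l)$ contains it. We get a clopen
partition whose $l$-th member contains $b_l$ and lies in $W(b_l)$. Let
$W_0$ be the union of the members with $b_l\notin N$, and list the
other members as $W_1,\dots,W_n$ in the order of the corresponding
ordinals. Then $(i)$ and $(ii)$ hold. To get $(iii)$, apply
Proposition 4.1 to each $\varphi_j$ and the image of
$\nu|_{Z_{\alpha_j}}$ under $x_{\alpha_j}$.\hfill$\diamondsuit$

\begin{theorem} {\it Assume CH. There is a first countable compact
space $K$ such that $C(K)$ is hereditarily Lindel\"of in the weak
topology, and hence in the pointwise topology, while
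$C(K)\times C(K)$ contains an uncountable set which is closed and
discrete in both topologies.}
\end{theorem}

{\bf Proof.} Take the space $K$ constructed above. The weak topology
is finer than the pointwise one, so the assertion about the square
follows from Proposition 4.4.

Suppose that the weak topology of $C(K)$ is not hereditarily
Lindel\"of. Then there are functions $f_\xi$ and weakly open sets
$U_\xi\ni f_\xi$, $\xi<\omega_1$, such that $f_\eta\notin U_\xi$ for
$\xi<\eta$. A basic weak neighborhood is given by finitely many Radon
measures, and their variations are dominated by a multiple of one
probability measure. So there are Radon probability measures $\nu_\xi$
and numbers $r_\xi>0$ such that $U_\xi$ contains every $f$ with
$\int|f-f_\xi|\,d\nu_\xi<r_\xi$. Passing to an uncountable subfamily,
we find $r,M>0$ such that $\|f_\xi\|\leq M$ for all $\xi$ and
\begin{equation}\label{sep}
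\int|f_\eta-f_\xi|\,d\nu_\xi\geq r\quad\mbox{whenever }\xi<\eta .
\end{equation}

Fix $\varepsilon>0$ with $(2M+3)\varepsilon<r$ and apply Proposition
4.5 to each pair $f_\xi$, $\nu_\xi$. Apart from the ordinals, the
resulting data range over a countable set. We may therefore assume
that $n$, $W_j$, $\psi$, $\varphi_j$ and $h_j$ do not depend on $\xi$.
Denote the ordinals by $\alpha_j(\xi)$. After a further thinning, each
map $\xi\mapsto\alpha_j(\xi)$ is constant or injective. Let $J$ be the
set of those $j$ for which it is injective. Thinning once more, we
make the sets $\{\alpha_j(\xi):j\in J\}$ pairwise disjoint. By
Proposition 4.2$(ii)$ and Condition $c)$ of Proposition 4.3, there are
$\xi<\eta$ such that
\begin{equation}\label{copy}
x_{\alpha_j(\eta)}=h_j\circ x_{\alpha_j(\xi)}\quad\mbox{on }
Z_{\alpha_j(\xi)}\mbox{ for every }j\in J .
\end{equation}
If $J$ is empty, we take any $\xi<\eta$.

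We estimate $|f_\eta-f_\xi|$ on three parts of $K$. On $\pi^{-1}(W_j)$
with $j\in\{0,\dots,n\}\setminus J$ both functions are within
$\varepsilon$ of the same function, so $|f_\eta-f_\xi|<2\varepsilon$
there. On the sets $\pi^{-1}(W_j)\setminus Z_{\alpha_j(\xi)}$,
$j\in J$, we have $|f_\eta-f_\xi|\leq2M$, and their total
$\nu_\xi$-measure is less than $\varepsilon$. Finally, on
$Z_{\alpha_j(\xi)}\subseteq\pi^{-1}(W_j)$, $j\in J$, Proposition
4.5$(i)$ and (\ref{copy}) give
$$
|f_\eta-f_\xi|<2\varepsilon+
|\varphi_j\circ h_j\circ x_{\alpha_j(\xi)}-
\varphi_j\circ x_{\alpha_j(\xi)}| .
$$
Integrating and using Proposition 4.5$(iii)$, we obtain
$$
\int|f_\eta-f_\xi|\,d\nu_\xi\leq
2\varepsilon+2M\varepsilon+\varepsilon<r,
$$
contrary to (\ref{sep}).\hfill$\diamondsuit$

\begin{corollary} {\it Assume CH. There is a compact space $K$ such
that $C_p(K)$ is perfectly normal and has no uncountable discrete
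subspace, while $C_p(K)\times C_p(K)$ is not normal. Moreover, in
neither the pointwise nor the weak topology can $C(K)$ be mapped
continuously onto its square.}
\end{corollary}

{\bf Proof.} Take $K$ from Theorem 4.6. A hereditarily Lindel\"of
space is perfectly normal, its discrete subspaces are countable and
its continuous images are Lindel\"of. By Reznichenko's theorem (see
\cite[Section I.5]{A2}), closed discrete subsets of a normal space
$C_p(X)$ are countable. Hence $C_p(K)\times C_p(K)=C_p(K\oplus K)$ is
not normal.\hfill$\diamondsuit$

\section{Lindel\"of squares and independence}

In this section we combine the results of Sections 3 and 4.

Let SA be the statement that every regular hereditarily separable
space is Lindel\"of. S.~Todor\v{c}evi\'c \cite{T1} proved that SA is
consistent with ZFC. The next proposition is due to Arhangel'skii
\cite{A3}, and we include its short proof for completeness. It uses
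Zenor's theorem \cite{Z}: if all finite powers of $X$ are hereditarily
separable, then $C_p(X)$ is hereditarily Lindel\"of.

\begin{proposition} {\it Assume SA. If $C_p(X)$ is hereditarily
Lindel\"of, then so is its square.}
\end{proposition}

{\bf Proof.} Let $V_1,\dots,V_n$ be pairwise disjoint open subsets of
$X$. Suppose that $\prod_jV_j$ is not hereditarily separable. Then
there are points $v_\xi$ and open sets $G_{\xi,j}\subseteq V_j$,
$\xi<\omega_1$, such that $v_\xi\in\prod_jG_{\xi,j}$ and
$v_\xi\notin\prod_jG_{\eta,j}$ for $\xi<\eta$. Take continuous
functions $g_{\xi,j}:X\to[0,1]$ equal to $1$ at $v_\xi(j)$ and to $0$
outside $G_{\xi,j}$, and put $f_\xi=\sum_jg_{\xi,j}$. The open set
$\{f:f(v_\xi(j))>0\mbox{ for all }j\}$ contains $f_\xi$ and no
$f_\eta$ with $\eta>\xi$, which is impossible. So $\prod_jV_j$ is
hereditarily separable.

The same argument applies to the complement of the diagonal in $X^2$,
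if we take disjoint sets $G_{\xi,1}$, $G_{\xi,2}$, the functions
$f_\xi=g_{\xi,1}-g_{\xi,2}$ and the open sets
$\{f:f(v_\xi(1))>0>f(v_\xi(2))\}$. By SA this complement is
Lindel\"of, so it is covered by countably many products of two
disjoint open sets. Taking finite intersections, we cover the set of
injective $n$-tuples by countably many products of $n$ pairwise
disjoint open sets. Thus this set is hereditarily separable for every
$n$. Each finite power of $X\oplus X$ is a finite union of copies of
such sets. By Zenor's theorem, $C_p(X\oplus X)$ is hereditarily
Lindel\"of.\hfill$\diamondsuit$

\begin{theorem} {\it Each of the following statements is false under
CH:

$(i)$ if $K$ is compact and $C_p(K)$ is Lindel\"of, then so is its
square;

$(ii)$ if $K$ is compact and $C(K)$ is weakly Lindel\"of, then so is
its square;

$(iii)$ if $C_p(X)$ is hereditarily Lindel\"of, then so is its square;

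$(iv)$ if a Banach space is weakly Lindel\"of, then so is its square.

If ZFC is consistent, then each of $(i)$, $(ii)$ and $(iii)$ is
independent of ZFC. If ZFC$+$PFA is consistent, then $(iv)$ is
independent of ZFC as well.}
\end{theorem}

{\bf Proof.} Under CH the space from Theorem 4.6 refutes all four
statements. By Corollary 3.3, statements $(i)$ and $(ii)$ follow from
${\rm MA}+\neg{\rm CH}$, and $(iv)$ follows from PFA. By Proposition
5.1, statement $(iii)$ follows from SA. Each of CH,
${\rm MA}+\neg{\rm CH}$ and SA is consistent relative to
ZFC.\hfill$\diamondsuit$

\end{document}
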